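\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Number of points of the moduli space of a curve in $(\mathbb{C}^2,0)$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the points of the whole moduli space of a germ of reduced plane curve, and of each of its Tjurina strata. Over finite fields of large characteristic, these numbers are polynomials in the size of the field, and we compute them from the desingularization. Over $\mathbb{C}$, they are the Hodge--Deligne polynomials of the strata.
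\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Z}, Zariski set out to describe the moduli space $M$ of a topological class of germs of plane curves, that is, the set of analytic classes that it contains. His examples convinced him that $M$ was too intricate for a general description, and much of the later work concerns its generic part. The dimension of that part was found by Delorme \cite{De} for branches with one Puiseux pair, and by Brian\c{c}on, Granger and Maisonobe \cite{BGM} for the class of $x^a+y^b=0$. Genzmer found it for all branches \cite{G1}, for unions of smooth curves \cite{G2}, and finally for all reduced curves \cite{G3}.

Less is known about the rest of $M$. The normal forms of Hefez, Hernandes and Rodrigues Hernandes \cite{HH,HR} decide whether two given curves are isomorphic; see also \cite{FR}. However, their parameters obey polynomial conditions that have to be found class by class. The strata $M_\tau\subset M$ on which the Tjurina number equals $\tau$, and related strata, have been studied for special topological classes \cite{LP,LuP,Pe,GH2}. We know of no published formula for the size of $M$ or of $M_\tau$ in an arbitrary class.

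This article gives such a formula. A topological class is encoded by the dual graph $\Gamma$ of the desingularization, so it makes sense over any field. Let $|M_\tau(\Fq)|$ be the number of curves with graph $\Gamma$, Tjurina number $\tau$ and an equation over $\Fq$, counted up to isomorphism over $\Fb$.

\begin{thm}\label{main}
For every topological class of reduced plane curves, there are an integer $p_0$ and polynomials $P_\tau\in\mathbb{Z}[q]$ with the following properties.
\begin{enumerate}
\item $|M_\tau(\Fq)|=P_\tau(q)$ for every $\tau$ and every finite field $\Fq$ of characteristic greater than $p_0$.
\item The Hodge--Deligne polynomial of the complex stratum $M_\tau$ is $P_\tau(xy)$.
\end{enumerate}
The polynomials $P_\tau$ are computed from $\Gamma$ by the formula of Theorem \ref{formula} when the branches are numbered, and by its variant in Section \ref{unmarked} when they are not.
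\end{thm}

Thus $P_\tau$ tells whether the value $\tau$ occurs in the class. Its degree is the dimension of $M_\tau$, its leading coefficient is the number of components of that dimension, and $P_\tau(1)$ is the Euler characteristic. The number of moduli computed in \cite{G1,G2,G3} is the degree of the first non-zero $P_\tau$. For the classes on which Zariski concentrated, the total count has a short expression.

\begin{thm}\label{onepair}
Consider the branches with semigroup $\Sigma=\langle a,b\rangle$, where $1<a<b$ are coprime, and put $e=ab-2a-2b$. Then
\[
\sum_\tau P_\tau(q)=1+\sum_{\gamma\in\Sigma,\ \gamma<e}q^{s_\gamma},
\qquad
s_\gamma=\#\bigl(\Sigma\cap[e-\gamma,e)\bigr)-\#\bigl(\Sigma\cap(0,\gamma]\bigr).
\]
\end{thm}

As in \cite{G2}, our tool is the Saito module of vector fields tangent to the curve. Instead of following one optimal vector field of a generic curve, we count all pairs made of a curve and a tangent vector field. Counting objects together with an endomorphism is the method behind the polynomials of Kac \cite{Kac} and Schiffmann \cite{Sch} for quivers and vector bundles. The replacement of a singularity by a thickened exceptional divisor comes from Laufer \cite{La2}, and the construction of foliations by gluing along a divisor comes from Lins Neto \cite{LN}. The main new step is Proposition \ref{key}: if the divisor is thickened in a suitable order, the curve and the vector field extend together without obstruction. The count then reduces to linear algebra on a tree of projective lines. We do not make $p_0$ explicit.

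\section{Notation}

The field $k$ is finite or algebraically closed, and $R=k[[x,y]]$. Let $S=\{f=0\}$ be a reduced curve. We leave aside the smooth curve and the node, for which $M$ is a point. Let
\[
\pi:X\to\operatorname{Spec}R
\]
be the minimal embedded desingularization of $S$. Its exceptional divisor is $D=D_1+\dots+D_N$, where $D_1$ comes from the first blowing-up. The strict transforms of the branches are $D_{N+1},\dots,D_{N+r}$. We put $B=D_1+\dots+D_{N+r}$ and call the singular points of $B$ \emph{corners}. The graph $\Gamma$ is the dual tree of $B$, weighted by the numbers $D_i^2$ for $i\le N$. The \emph{valence} $v_i$ is the number of corners on $D_i$. At least one valence is $\ge3$.

The graph $\Gamma$ is fixed throughout, and $\mu$ is the Milnor number of the complex curves with this graph. A curve is \emph{marked} if the components of $B$ are geometrically irreducible and are identified with the vertices of $\Gamma$. This amounts to numbering the branches. The moduli space of marked curves is $M^\bullet$, so that $M=M^\bullet/\Aut\Gamma$. The index $\tau$ selects the curves with $\dim R/(f,f_x,f_y)=\tau$. The $\Fq$-points of these spaces are the classes over $\Fb$ that are fixed by Frobenius. Curves are marked until Section \ref{unmarked}.

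Let $\Theta=T_X(-\log B)$. If $u_i$ is a local equation of $D_i$, $i\le N$, there is an exact sequence
\begin{equation}\label{euler}
0\to\cO_{D_i}\cdot u_i\partial_{u_i}\to\Theta|_{D_i}\to\cO_{\mathbb{P}^1}(2-v_i)\to0 .
\end{equation}
Let $K$ be the divisor of $\pi^*(dx\wedge dy)$. Let $C=\pi^*S-K-B$ be the divisor of $f\,\partial_x\wedge\partial_y$ as a section of $\det\Theta$. Both are supported on $D$, and they are determined by
\[
K\cdot D_i=-2-D_i^2,\qquad C\cdot D_i=2-v_i .
\]
The letters $A,F,G,H$ stand for divisors supported on $D$. For $G\ge0$, the Riemann--Roch formula gives
\[
\theta(G):=\chi(G,\Theta)=G\cdot(C-K-G).
\]

The module $\Der(S)$ of vector fields tangent to $S$ is reflexive, hence free of rank $2$. A basis $\xi_1,\xi_2$ can be chosen with $\xi_1\wedge\xi_2=f\,\partial_x\wedge\partial_y$ \cite{Sa2}. For two power series $\alpha,\beta$, we write $\iota(\alpha,\beta)$ for the colength of the ideal that they generate, and we agree that $t^\infty=0$.

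Compact groups carry their Haar measure of volume $1$. The \emph{mass} of a finite groupoid is the sum of $1/|\Aut|$ over its isomorphism classes. Given a functor between finite groupoids, the mass of the source is obtained by weighting each class of the target with the mass of its fiber.

\section{Dual graph and intersection numbers: two combinatorial remarks.}

The first remark fixes the order in which $D$ will be thickened.

\begin{lem}\label{order}
There is a sequence $D=G_0<G_1<\cdots$, each term obtained from the preceding one by adding one component, whose coefficients tend to infinity and such that, for all $j\le N$,
\[
G_n\cdot D_j\le v_j-1\quad\text{for all }n,\qquad \lim_n G_n\cdot D_j=-\infty .
\]
\end{lem}

\begin{proof}
The intersection form is unimodular and negative definite. So there is a divisor $H=\sum h_jD_j$, with all $h_j>0$, such that $H\cdot D_j=-1$ for all $j$. Given $G_n=\sum g_jD_j$, let $\rho_n=\min_j g_j/h_j$, and add a component at which this minimum is reached. The sequence $\rho_n$ is positive and non-decreasing. Each ratio $(g_j-1)/h_j$ is either $0$ or an earlier minimum. Hence $G_n=\rho_nH+\sum\varepsilon_jD_j$ with $0\le\varepsilon_j\le1$. It follows that $\rho_n\to\infty$ and that $G_n\cdot D_j\le v_j-\rho_n$.
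\end{proof}

The second remark concerns the intersection number of two random series. Let $\cO=\Fq[[u,w]]$ and let $g$ be a non-constant monomial. For a pair of elements of $\cO/(g)$, let $\Phi$ be the mean of $t^{\iota(\alpha,\beta)}$ over all its lifts $(\alpha,\beta)\in\cO^2$. Two pairs that generate the same ideal of a local ring differ by an invertible matrix, and automorphisms of $\cO/(g)$ lift to $\cO$. So $\Phi$ depends only on the ideal generated by the pair, up to automorphisms of $\cO/(g)$. For the unit ideal, $\Phi=1$.

\begin{lem}\label{local}
\begin{enumerate}
\item For $g=u$, the series $\Phi_n$ attached to the ideals $(w^n)$ satisfy
\[
\sum_{n\ge0}\Phi_nz^n=\prod_{j\ge1}\frac{1-q^{-j}t^jz}{1-q^{1-j}t^jz}.
\]
\item The mean of $t^{\iota(\alpha,\beta)}$ over the whole of $\cO^2$ is
\[
J(q,t)=(1-q^{-2})\prod_{j\ge1}\frac{1-q^{-j-2}t^j}{1-q^{-j-1}t^j}.
\]
\item For $g=uw$, the proper ideals of finite colength are $(u^i+\gamma w^j)$ and $(u^i,w^j)$, with $i,j\ge1$ and $\gamma\in\Fq^\times$. Their series $\Phi^+_{ij}$ and $\Phi^-_{ij}$ are given by elements of $\mathbb{Z}[q^{\pm1}][[t]]$ that depend only on $i$ and $j$.
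\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $\alpha\equiv w^n$ and $\beta=u\beta'$ with $\beta'$ uniform. Then $\iota(\alpha,\beta)=n+\iota(\alpha,\beta')$. Sorting by the order of $\beta'(0,w)$ gives
\[
t^{-n}\Phi_n=(1-q^{-1})\sum_{j<n}q^{-j}\Phi_j+q^{-n}\Phi_n .
\]
The difference of two consecutive relations reads
\[
(1-q^{-n}t^n)\Phi_n=t(1-q^{-n}t^{n-1})\Phi_{n-1}.
\]
The product follows from the $q$-binomial theorem with base $t/q$.

(2) A random pair generates $(w^n)$ modulo $u$ with probability $(1-q^{-2})q^{-2n}$. Put $z=q^{-2}$ in (1).

(3) Suppose that a pair vanishes to orders $i$ and $j$ on the two axes. By Nakayama's lemma, it generates $(u^i,w^j)$ if its two leading vectors are independent, and some $(u^i+\gamma w^j)$ if they are proportional. These ideals have colengths $i+j-1$ and $i+j$. The same argument applies to any number of generators.

For $\Phi^+_{ij}$, take $\alpha\equiv u^i+\gamma w^j$ and $\beta=uw\beta'$. Then $\iota(\alpha,\beta)=i+j+\iota(\alpha,\beta')$. Modulo $uw$, the ideal $(\alpha,\beta')$ equals $(\alpha)$ with probability $q^{-i-j}$. It equals a larger ideal $I$ of colength $n$ with probability $(1-q^{-1})q^{-n}$ if $I/(\alpha)$ is cyclic, and never otherwise. Therefore
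\begin{multline}\label{plus}
t^{-i-j}\Phi^+_{ij}=q^{-i-j}\Phi^+_{ij}\\
+(1-q^{-1})\Bigl(1+(q-1)\sum_{i'<i,\,j'<j}q^{-i'-j'}\Phi^+_{i'j'}+{\sum}'q^{1-i'-j'}\Phi^-_{i'j'}\Bigr).
\end{multline}
Here the indices are positive, and $\sum'$ runs over the $i'\le i$, $j'\le j$ with $i'=i$ or $j'=j$.

For $\Phi^-_{ij}$, take $\alpha=u\alpha_1$ and $\beta=w\beta_1$, where $\alpha_1=u^{i-1}+w\alpha'$ and $\beta_1=w^{j-1}+u\beta'$. Then $\iota(\alpha,\beta)=i+j-1+\iota(\alpha_1,\beta_1)$. So $\Phi^-_{ij}=t^{i+j-1}$ if $i=1$ or $j=1$.

Let $i,j\ge2$. On the $u$-axis, the pair $(\alpha_1,\beta_1)$ has order $i'<i-1$ with probability $\varpi^i_{i'}=(1-q^{-1})q^{1-i'}$, and its leading vector is then proportional to $(0,1)$. It has order $i-1$ with probability $\varpi^i_{i-1}=q^{2-i}$, and its leading vector is then $(1,\gamma)$ with $\gamma$ uniform in $\Fq$. The other axis is symmetric and independent. Hence
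\begin{equation}\label{minus}
\Phi^-_{ij}=t^{i+j-1}\sum_{i'<i,\,j'<j}\varpi^i_{i'}\varpi^j_{j'}\bigl(\varepsilon\Phi^+_{i'j'}+(1-\varepsilon)\Phi^-_{i'j'}\bigr),
\end{equation}
where $\varepsilon$ is $0$, $q^{-1}$ or $(q-1)q^{-2}$ according as none, one or both of the equalities $i'=i-1$, $j'=j-1$ hold. Relations (\ref{plus}) and (\ref{minus}) prove (3) by induction on $i+j$.
\end{proof}

\section{Vector fields on neighborhoods of the exceptional divisor.}

\subsection{Definition of a neighborhood.}

\begin{defn}\label{nbhd}
Let $G=\sum g_iD_i\ge D$, and put $g_j=0$ for $j>N$. A \emph{$G$-neighborhood} is a projective $k$-scheme $Y$, together with line bundles $\cO(D_j)$ and sections $u_j$ of them for $1\le j\le N+r$, such that:
\begin{enumerate}
\item for $i\le N$, the zero scheme of $u_i$ is a projective line $D_i$. These lines cover $Y$, the degree of $\cO(D_j)$ on $D_i$ is the one prescribed by $\Gamma$, and no three sections $u_j$ have a common zero;
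\item at a closed point $c\in D_i$, the complete local ring is $k(c)[[u_i,u_j]]/(u_i^{g_i}u_j^{g_j})$ if another section $u_j$ vanishes at $c$, and $k(c)[[u_i,w]]/(u_i^{g_i})$ otherwise.
\end{enumerate}
An isomorphism consists of isomorphisms of the schemes and of the line bundles which preserve the sections.
\end{defn}

A curve $S$ defines a $G$-neighborhood $Y_G(S)$, namely the divisor $G\subset X$.

In local trivializations, an infinitesimal automorphism of $Y$ is a derivation $\delta$ together with functions $c_j$ such that $\delta u_j=c_ju_j$. These form a locally free sheaf of rank $2$, with basis $u_i\partial_{u_i},u_j\partial_{u_j}$ or $u_i\partial_{u_i},\partial_w$. On $Y_G(S)$ it is the restriction of $\Theta$. We denote it by $\Theta$ in all cases; it satisfies (\ref{euler}).

The next lemma is an instance of logarithmic deformation theory \cite{Kato}.

\begin{lem}\label{ext}
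Every $G$-neighborhood $Y$ extends to $G+D_i$. The classes of extensions form a torsor under $H^1(D_i,\Theta(-G))$, and each extension has automorphism group $H^0(D_i,\Theta(-G))$. Consequently, over $\Fq$, the extensions of $Y$ to any $G'\ge G$ have mass $q^{\theta(G)-\theta(G')}$.
\end{lem}

\begin{proof}
Trivialize the line bundles near a point. The sections $u_j$ that vanish there define a smooth morphism from $Y$ to the subscheme $\prod u_j^{g_j}=0$ of $\mathbb{A}^1$ or $\mathbb{A}^2$. Locally, an extension is a lift of this smooth morphism over a square-zero thickening of its target. So extensions exist locally and are locally isomorphic. The ideal of $Y$ in an extension is $\cO(-G)|_{D_i}$, so the sheaf of automorphisms of an extension is $\Theta(-G)|_{D_i}$. The obstruction to gluing lies in an $H^2$, which vanishes on a curve.
\end{proof}

We say that $G\ge D$ is \emph{large} if $G\cdot D_j\le-2v_j$ for all $j\le N$.

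\begin{prop}\label{dictionary}
Every $G$-neighborhood is of the form $Y_G(S)$. If $G$ is large, then $H^1(X,\Theta(-G))=0$, and $Y_G(S)$ determines $S$ up to isomorphism over $k$.
\end{prop}

\begin{proof}
By Lemma \ref{ext}, a neighborhood extends to a regular formal surface $\mathfrak{X}$. Let $Z$ be the fundamental cycle of $\Gamma$. On a desingularization it is the divisor of the maximal ideal, so $Z^2=Z\cdot D_1=-1$ and $Z\cdot D_i=0$ for $1<i\le N$. By \cite[Theorem 4.2]{La1}, one passes from $D_1$ to $Z$ by steps $F\mapsto F+D_i$ with $F\cdot D_i=1$. This is a property of $\Gamma$ alone.

The ideals $\cO(-nZ-F)$ therefore filter $\cO_{\mathfrak{X}}(-Z)$, with quotients of degree $\ge-1$ on projective lines. So a basis of sections of $\cO(-Z)|_{D_1}=\cO(1)$ lifts to two functions $x,y$ on $\mathfrak{X}$. They generate $\cO(-Z)$, because this bundle has degree $0$ on the other components and $D$ is connected. Thus $\mathfrak{X}$ is proper over $\operatorname{Spf}R$.

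The bundle $\cO(-H)$ is ample, so $\mathfrak{X}$ is the completion of a regular projective $R$-scheme $X$ \cite[5.4.5]{EGA}. The map $X\to\operatorname{Spec}R$ is dominant since $x/y$ is not constant on $D_1$, and its degree is $-Z^2=1$. It is therefore a composition of blowing-ups. The images of the $D_j$, $j>N$, form the required curve $S$.

Now let $G$ be large. Increase a divisor $F$ from $0$ to $D$, one component at a time, and then along the sequence of Lemma \ref{order}. Each step $F\mapsto F+D_i$ has $F\cdot D_i\le v_i$. So $H^1(D_i,\Theta(-G-F))=0$ by (\ref{euler}). The theorem on formal functions gives $H^1(X,\Theta(-G))=0$. By Lemma \ref{ext}, the formal surface $\mathfrak{X}$ is determined by $Y_G(S)$. It determines in turn $R=H^0(\cO_{\mathfrak{X}})$ and the ideals $H^0(\cO(-D_j))$ of the branches.
\end{proof}

For a curve $S$ over $\Fq$ and a large divisor $G$, put
\begin{equation}\label{nu}
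\nu(S)=\frac{q^{h^0(G,\Theta)}}{|\Aut Y_G(S)|}.
\end{equation}
Replace $G$ by any $G'\ge G$. Since $h^1(G',\Theta)=h^1(G,\Theta)=h^1(X,\Theta)$, the numerator is multiplied by $q^{\theta(G')-\theta(G)}$. So is the denominator, by Lemma \ref{ext} and Proposition \ref{dictionary}. Hence $\nu(S)$ does not depend on $G$.

\subsection{Numerical property of a tangent vector field.}

Let $\xi\ne0$ be a section of $\Theta$ on $X$. We denote by $A(\xi)$ the largest divisor supported on $D$ along which it vanishes. We denote by $\ell(\xi)\in\mathbb{N}\cup\{\infty\}$ the dimension over $k$ of the zero scheme of $\xi$, seen as a section of $\Theta(-A(\xi))$; that is, the dimension of its ring of functions.

\begin{prop}\label{numerical}
Fix a large divisor $G$. There is an integer $p_0$ such that every curve $S$ with graph $\Gamma$, in characteristic $0$ or greater than $p_0$, has the following properties.
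\begin{enumerate}
\item $\Der(S)=H^0(X,\Theta)$.
\item If $\xi=\alpha\xi_1+\beta\xi_2\ne0$ and $A=A(\xi)$, then
\[
\iota(\alpha,\beta)+\tau(S)-\mu=A\cdot(C-A)+\ell(\xi).
\]
\item The algebraic group $\mathbf{A}=\Aut Y_G(S)$ is smooth of dimension $h^0(G,\Theta)$. Its identity component $\mathbf{A}^0$ is unipotent if $\tau(S)\ne\mu$. If $\tau(S)=\mu$, the quotient of $\mathbf{A}^0$ by its unipotent radical is the split torus $\mathbb{G}_m$.
\end{enumerate}
\end{prop}

\begin{proof}
Truncating the equations of the branches at a high order, which depends only on $\Gamma$ and $G$, does not change $Y_G(S)$. So every class is represented in one constructible set $V$ of tuples of polynomials, defined over $\mathbb{Z}$. Spread out from generic points and discard finitely many primes. Then $V$ is a finite union of strata over which the desingularization, $Y_G(S)$ and $\mathbf{A}$ exist in families. A constructible property that holds on $V$ in characteristic $0$ therefore holds in all large characteristics. We call this \emph{spreading out}. Except for the splitting in (3), we may assume that $k$ is algebraically closed.

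(1) Sections of $\Theta$ descend to the plane. Conversely, let $\{g=0\}$ be the reduced total transform of $S$ at a center of blowing-up, and let $\xi$ be tangent to it. Then $\xi$ preserves the proper ideal $T=(g,g_u,g_w)$. The colength of $T$ is bounded on $V$, and we take $p_0$ above this bound. Suppose that $\xi(u)$ is a unit, and let $u^j$ be the first power of $u$ in $T$. Then $ju^{j-1}\in T$, which is impossible. The same holds for $w$. So $\xi$ vanishes at the center and lifts to a vector field tangent to the new component. This proves (1) by induction.

(2) If $\alpha$ and $\beta$ have a common factor, both sides are infinite. Otherwise the zero scheme $W$ of $\xi\in H^0(\Theta(-A))$ is finite, and the wedge product with $\xi$ gives an exact sequence
\[
0\to\cO(A)\to\Theta\to\mathcal{I}_W(C-A)\to0 .
\]
The image of $H^0(\Theta)$ is the ideal $(\alpha,\beta)\subset R$. For every $F$, one has
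\[
\psi(F):=\dim R/H^0(\cO(F))+h^1(\cO(F))=\tfrac12F\cdot(K-F).
\]
Indeed, both sides vanish at $0$, and both increase by $F\cdot D_i+1$ when $F$ is replaced by $F-D_i$. The corresponding sum for $\mathcal{I}_W(F)$ is $\psi(F)+\ell(\xi)$. Since $H^0(\cO(A))=R$, the cohomology sequence yields
\begin{equation}\label{h1}
\begin{aligned}
h^1(\Theta)+\iota(\alpha,\beta)&=\psi(A)+\psi(C-A)+\ell(\xi)\\
&=\psi(C)+A\cdot(C-A)+\ell(\xi).
\end{aligned}
\end{equation}

In characteristic $0$, apply this to $\xi=f_y\partial_x-f_x\partial_y$. The map $\Theta\to\cO(C)$ is then the contraction with $df/f$, whose image is $\cO_X$. So $A=C$ and $\ell(\xi)=0$. Moreover $(\alpha,\beta)$ is the ideal quotient $(f_x,f_y):f$, which has colength $\mu-\tau$. We recover the known equality
\[
h^1(\Theta)=\psi(C)-\mu+\tau;
\]
compare \cite{W,Ma,GH1}. It holds in large characteristic by spreading out. Together with (\ref{h1}), it gives (2).

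(3) The group $\mathbf{A}$ is affine of finite type, because it acts on the ample bundle $\cO(-H)$. Its Lie algebra is $H^0(G,\Theta)$. It is smooth in characteristic $0$, and so in large characteristic by spreading out.

Choose $i$ with $v_i\ge3$. Then $\mathbf{A}$ fixes $D_i$ pointwise and acts on $\cO(D_i)|_{D_i}$ by a character $\lambda$, which is defined over the ground field. We claim that $\ker\lambda$ contains no non-trivial torus. Suppose that a torus acts trivially on $D_j$ and on $\cO(D_j)|_{D_j}$. Let $D_l$ be an exceptional component meeting $D_j$ at $c$. The torus acts trivially on $T_cD_l=\cO(D_j)|_c$ and on $\cO(D_l)|_c=T_cD_j$. So it acts trivially on $D_l$ and on $\cO(D_l)|_{D_l}$. A torus of $\ker\lambda$ thus acts trivially on $Y_D(S)$. By Lemma \ref{ext}, the automorphisms with this property form a unipotent group. The claim follows.

It remains to see that $\lambda$ is surjective exactly when $\tau=\mu$. By spreading out, we may work in characteristic $0$. There, surjectivity means $d\lambda\ne0$. The map $\Der(S)\to H^0(G,\Theta)$ is onto. A field $\xi\in\Der(S)$ restricts on $D_i$ to $\gamma u_i\partial_{u_i}$, with $\gamma=\pm d\lambda(\xi)$, and $\xi(f)/f$ takes the value $\gamma\operatorname{ord}_{D_i}f$ at the origin. So $d\lambda\ne0$ if and only if $f\in(f_x,f_y)$.
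\end{proof}

From now on, $k=\Fq$ has characteristic $p>p_0$. We will enlarge $p_0$ a few times, always in terms of $\Gamma$ only. Put $\omega_\mu=q/(q-1)$, and $\omega_\tau=1$ for $\tau\ne\mu$.

A class of neighborhoods over $\Fb$ that is fixed by Frobenius descends to $\Fq$. By Lang's theorem, its forms correspond to the twisted conjugacy classes of $\mathbf{A}/\mathbf{A}^0$, and the sum of $|\mathbf{A}^0(\Fq)|/|\mathbf{A}(\Fq)|$ over these forms is $1$. Property (3) therefore gives
\begin{equation}\label{lang}
\sum_{\tau(S)=\tau}\nu(S)=\omega_\tau\,|M^\bullet_\tau(\Fq)|,
\end{equation}
where $S$ runs over the curves over $\Fq$, up to isomorphism over $\Fq$.

\subsection{Extension of a vector field.}

Fix $A\ge0$. Let $Y$ be a $G$-neighborhood and $L$ a line bundle on $Y$ with degrees $-A\cdot D_i$. Let $\xi\in H^0(Y,\Theta\otimes L)$ have finitely many zeros. At a zero $c$ of degree $d$, the two coordinates of $\xi$ define a series $\Phi$ as in Section 2, with $(q^d,t^d)$ in place of $(q,t)$. We denote it by $\Phi_c(\xi)$, and we put
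\[
\Phi(\xi)=\prod_c\Phi_c(\xi).
\]
Let $m_A(G)$ be the mass, weighted by $\Phi(\xi)$, of the pairs $(Y,\xi)$ with $L=\cO(-A)$.

On a fixed surface, $\xi$ need not extend to a larger neighborhood. It does extend if the neighborhood is allowed to vary, and the proof below shows that the mass of its extensions is always the same.

\begin{prop}\label{key}
Along the sequence of Lemma \ref{order}, one has
\[
m_A(G_n)=q^{-2A\cdot(G_n-D)}\,m_A(D).
\]
\end{prop}

\begin{proof}
We let $L$ vary as well. By Proposition \ref{dictionary}, $Y$ is a divisor in a desingularization $X$. So $H^1(\cO_Y)=0$, and every line bundle on $Y$ extends to $X$, where it is determined by its degrees. Hence $L\simeq\cO(-A)$, and the weighted mass of the triples $(Y,L,\xi)$ is
\begin{equation}\label{triples}
\frac{m_A(G)}{|H^0(\cO_Y)^\times|}=\frac{m_A(G)}{(q-1)q^{\chi(\cO_G)-1}}.
\end{equation}

Fix a triple for $G=G_n$, and let $G'=G_{n+1}=G+D_i$. The pair $(Y,L)$ has an extension $(Y',L')$, and all its extensions are locally isomorphic. Their sheaf of automorphisms $\cK$ fits into an exact sequence
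\[
0\to\cO(-G)|_{D_i}\to\cK\to\Theta(-G)|_{D_i}\to0 .
\]
The local extensions of $\xi$ form a torsor under $\cF=\Theta\otimes L(-G)|_{D_i}$. A section $\eta$ of $\cK$ acts on them by adding the Lie derivative $d\eta$ of $\xi$ along $\eta$. The map $d:\cK\to\cF$ is $\Fq$-linear, and on $\cO(-G)|_{D_i}$ it is the multiplication by $\xi$.

Extensions of the triple are therefore governed by the hypercohomology of the complex $\cK\to\cF$, placed in degrees $0$ and $1$. The obstruction lies in $\mathbb{H}^2=H^1(\cF/d\cK)$. If it vanishes, the classes of extensions form a torsor under $\mathbb{H}^1$, and their automorphism group is $\mathbb{H}^0$.

Let $I\subset\cO_{D_i}$ be the ideal generated by the coordinates of $\xi$, let $z$ be its colength, and put $\cF'=I\cF+d\cK$. We claim that
\begin{equation}\label{vanishing}
H^1(D_i,\cF'/d\cK)=0 .
\end{equation}
Put $l=-A\cdot D_i$. The sheaf $\cF'/d\cK$ is a quotient of the line bundle $I\cF/\cO(-G)\xi$, whose degree is
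\[
\delta=(2-v_i)+2l-2z-G\cdot D_i .
\]
On a curve, $H^1$ is right exact on abelian sheaves. So (\ref{vanishing}) holds whenever $\delta\ge-1$.

\emph{Case 1: the image of $\xi$ in the quotient $\cO(l+2-v_i)$ of (\ref{euler}) is not zero.} This is the non-dicritical case. Here $z\le l+2-v_i$, and Lemma \ref{order} gives
\[
\delta\ge v_i-2-G\cdot D_i\ge-1 .
\]

\emph{Case 2: this image is zero.} This is the dicritical case. Here $z=l$ and $\delta=2-v_i-G\cdot D_i$. So $\delta\ge-1$ as soon as $n$ exceeds a bound $n_0$ that depends only on $\Gamma$. Take $p_0$ above the coefficients of $G_{n_0}$, and let $n\le n_0$. Away from the corners, write $\xi=\alpha\,u\partial_u+u\beta\,\partial_w$, where $u=u_i$ and $\alpha|_{D_i}\ne0$. For every function $\varphi$, one has
\[
[u^{g_i}\varphi\,\partial_w,\xi]\equiv u^{g_i}\bigl(\varphi\,\partial_w\alpha\;u\partial_u-g_i\alpha\varphi\,\partial_w\bigr)\pmod{u^{g_i+1}\Theta}.
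\]
The integer $g_i$ is invertible in $\Fq$, and $d\cK$ contains $\cO(-G)\xi$. So $d$ is onto outside the corners and the zeros of $\alpha$. Thus $\cF'/d\cK$ has finite support, and (\ref{vanishing}) is proved.

The sheaf $\cF/\cF'$ is a sum of finite groups $Q_c$, supported at the zeros $c$ of $\xi$ on $D_i$. So (\ref{vanishing}) has two consequences. First, $\mathbb{H}^2=0$. Hence the triple extends, and its extensions have mass $q^{\chi(\cF)-\chi(\cK)}$. Second, the map $\mathbb{H}^1\to\bigoplus_cQ_c$ is onto.

We turn to the weights. Fix a local extension $\xi'$ of $\xi$ at a zero $c\in D_i$. The germ at $c$ of any extension of the triple is isomorphic to $(Y',L',\xi'+\sigma_c)$, where $\sigma_c\in\cF_c$ is defined modulo $d\cK_c$. Adding an element of $I\cF_c$ multiplies the coordinates by an invertible matrix. So $\Phi_c(\xi'+\sigma_c)$ depends only on the class of $\sigma_c$ in $Q_c$. By the second consequence, these classes are uniform and independent as the extension runs over its torsor.

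The mean of $\Phi_c(\xi'+\sigma_c)$ over $Q_c$ is $\Phi_c(\xi)$. Indeed, a uniform lift of the coordinates to the power series ring can be chosen in two stages, the first of which is a uniform lift to $G'$. The factors of $\Phi$ at zeros outside $D_i$ do not change. Hence the weighted mass of the extensions is $q^{\chi(\cF)-\chi(\cK)}\Phi(\xi)$. Finally,
\[
\chi(\cF)-\chi(\cK)=-2A\cdot D_i-\chi(\cO_{G'})+\chi(\cO_G).
\]
By (\ref{triples}), we obtain $m_A(G')=q^{-2A\cdot D_i}m_A(G)$.
\end{proof}

\subsection{Vector fields along the reduced divisor.}

For a $D$-neighborhood, put
\[
\cN_A(q,t)=\sum_\xi\Phi(\xi),
\]
where $\xi$ runs over the elements of $H^0(D,\Theta(-A))$ with finitely many zeros. Put also
\[
\kappa(q)=(q-1)^{N-2}\prod_{i=1}^N\frac{(q+1)q\cdots(q+2-v_i)}{q^3-q}.
\]

\begin{prop}\label{reduced}
The series $\cN_A$ is given by an element of $\mathbb{Q}[q^{\pm1}][[t]]$ that can be computed from $\Gamma$ and $A$ alone. Moreover, $m_A(D)=\kappa(q)\,\cN_A(q,t)$.
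\end{prop}

\begin{proof}
\emph{Step 1.} Let $T\subset D$ be a connected union of components and $L$ a line bundle on $T$. We show that $h^0(T,\Theta\otimes L)$ depends only on the degrees of $L$.

At a corner, the basis $u_i\partial_{u_i},u_j\partial_{u_j}$ identifies the fiber of $\Theta$ with $k^2$. Root $T$ at a component $D_i$. Let $c_0$ be a corner of $D_i$ that is not a node of $T$, if there is one. Let $W\subset k^2$ be the space of values at $c_0$ of the sections of $\Theta\otimes L$. We show at the same time that $W$ depends only on the degrees. More precisely, $W$ is $0$, or $k^2$, or the reduction of a rational line taken from a finite list that depends only on $\Gamma$.

Let $T_1,\dots,T_m$ be the subtrees attached to $D_i$, at corners $c_1,\dots,c_m$. Let $W_1,\dots,W_m$ be the spaces that they define by induction. Put
\[
U=\{\sigma\in H^0(D_i,\Theta\otimes L):\ \sigma(c_j)\in W_j\text{ for }1\le j\le m\}.
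\]
Then $h^0(T)=\dim U+\sum_j(h^0(T_j)-\dim W_j)$ and $W=U(c_0)$. Let $l=\deg L|_{D_i}$, and let $E$ be the line spanned by $u_i\partial_{u_i}$. By (\ref{euler}), there are three cases.
\begin{itemize}
\item Suppose $l<v_i-2$. Then $U$ consists of the sections of $\cO(l)$ that vanish at those $c_j$ for which $E\not\subset W_j$. One has $W=E$ if $U\ne0$, and $W=0$ otherwise.
\item Suppose $l>v_i-2$. The sections of the subbundle $\cO(l)$ then take arbitrary values at the corners. So $U$ maps onto the space $U'$ of sections of $\cO(l+2-v_i)$ that vanish at those $c_j$ for which $W_j\subset E$. The kernel has dimension $l+1-\#\{j:E\not\subset W_j\}$. One has $W=k^2$ if $U'\ne0$, and $W=E$ otherwise.
\item Suppose $l=v_i-2$. Then $\Theta\otimes L\simeq\Omega^1_X(\log B)$ on $D_i$. A section is determined by its residue $r_i$ along $D_i$ and its residues $r_j$ along the $v_i$ neighbors. They are subject only to the Camacho--Sad relation $r_iD_i^2+\sum r_j=0$, which is the residue theorem here. So $U$ is defined by a linear system with integer coefficients, taken from a finite list. We take $p_0$ above all the minors involved. Then $\dim U$ and $W$ can be computed over $\mathbb{Q}$.
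\end{itemize}
This completes the induction. Notice that $p_0$ does not depend on $L$.

\emph{Step 2.} The sections that vanish on some components of $T$ are the sections on the other components, with $L$ twisted down at the points of attachment. By Step 1 and inclusion--exclusion, the number of sections with finitely many zeros is a polynomial in $q$.

Imposing a zero at a smooth closed point of $T$ twists $L$ down. Imposing a zero at a node cuts $T$ in two and twists $L$ down on both sides. The number of smooth closed points of a given degree on a component is a polynomial in $q$, and only boundedly many zeros can be imposed. A second inclusion--exclusion shows that the number of nowhere vanishing sections is a polynomial in $q$, which depends only on $T$ and on the degrees of $L$.

\emph{Step 3.} Let $\xi\in H^0(D,\Theta(-A))$ have zero divisor $z_i$ on $D_i$, and let $\Lambda$ be the set of nodes of $D$ at which it vanishes. By Lemma \ref{local}, $\Phi(\xi)$ is determined by two data. The first is the list of degrees and multiplicities in the $z_i$. The second is the set of nodes in $\Lambda$ at which the two leading vectors of $\xi$ are proportional.

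Fix the $z_i$ and a subset $\Lambda'\subset\Lambda$. We count the sections whose leading vectors are proportional at every node of $\Lambda'$. There are $(q-1)^{|\Lambda'|}$ choices for the ratios. Each choice glues the bundles $\cO(-A)|_{D_i}(-z_i)$ into a line bundle $L$ on the curve $D$ cut at $\Lambda\setminus\Lambda'$. The section $\xi$ becomes an arbitrary nowhere vanishing section of $\Theta\otimes L$. So Step 2 gives the count.

Inclusion--exclusion on $\Lambda'$ then counts the sections with prescribed second datum. The number of families $(z_i)$ with prescribed degrees and multiplicities is a polynomial in $q$. This proves the first assertion.

\emph{Step 4.} It remains to see that the $D$-neighborhoods have mass $\kappa(q)$. The $i$-th factor of the product is the mass of the projective lines with $v_i$ numbered points. These data determine the nodal curve and the bundles $\cO(D_j)$ for $j>N$. For $i\le N$, the pair $(\cO(D_i),u_i)$ is determined on the components other than $D_i$. On $D_i$ it is a bundle of given degree, with $q-1$ automorphisms, and it has to be glued at each node lying on $D_i$. Since $D$ has $N-1$ nodes, the bundles contribute $(q-1)^{2(N-1)-N}$.
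\end{proof}

\section{Number of points of the moduli space.}

\subsection{The formula.}

\begin{thm}\label{formula}
For every finite field $\Fq$ of characteristic greater than $p_0$,
\begin{equation}\label{eq:formula}
\sum_\tau\omega_\tau\,|M^\bullet_\tau(\Fq)|\,t^{\tau-\mu}
=\frac{\kappa(q)}{J(q,t)}\sum_{A\ge0}q^{A\cdot(A+K-C+2D)}\,t^{A\cdot(C-A)}\,\cN_A(q,t).
\end{equation}
\end{thm}

The intersection form is negative definite, so each power of $t$ receives contributions from finitely many divisors $A$.

\begin{proof}
Put
\[
I_A=\sum_S\nu(S)\int_{\{\xi\in\Der(S):\,A(\xi)=A\}}t^{\ell(\xi)}\,d\xi .
\]
The coordinates $(\alpha,\beta)$ of $\xi$ in a Saito basis are uniform in $R^2$. So Proposition \ref{numerical}(2), Lemma \ref{local}(2) and (\ref{lang}) give
\[
\sum_At^{A\cdot(C-A)}I_A=J\sum_S\nu(S)\,t^{\tau(S)-\mu}=J\sum_\tau\omega_\tau|M^\bullet_\tau(\Fq)|\,t^{\tau-\mu}.
\]

We compute $I_A$ modulo $t^e$, for an arbitrary $e$. Take $G=G_n$ such that $G$ and $G+A$ are large and all coefficients of $G$ exceed $e$. The map $\Der(S)\to H^0(G+A,\Theta)$ is onto, and its fibers have volume $q^{-h^0(G+A,\Theta)}$. The condition $A(\xi)=A$ means that the image $\bar\xi$ lies in the subspace $H^0(G,\Theta(-A))$ and has finitely many zeros as a section of $\Theta(-A)$.

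By Nakayama's lemma, $\min(\iota(\alpha,\beta),e)$ depends only on the $e$-jets of $\alpha$ and $\beta$. Hence $t^{\ell(\xi)}\equiv\Phi(\bar\xi)$ modulo $t^e$. Use (\ref{nu}) for the divisor $G+A$, and then Lemma \ref{ext} and Proposition \ref{dictionary}. This gives
\[
I_A\equiv\sum_S\frac{1}{|\Aut Y_{G+A}(S)|}\sum_{\bar\xi}\Phi(\bar\xi)=q^{\theta(G)-\theta(G+A)}\,m_A(G)\pmod{t^e}.
\]
Now $\theta(G)-\theta(G+A)=2A\cdot G-\theta(A)$. By Propositions \ref{key} and \ref{reduced}, the right-hand side equals $q^{2A\cdot D-\theta(A)}\kappa\,\cN_A$. It does not depend on $e$, so it equals $I_A$.
\end{proof}

Since $\tau\le\mu$, only the finitely many divisors with $A\cdot(C-A)\le0$ are needed in practice. One lists them, computes $\cN_A$ by the steps of Proposition \ref{reduced}, and expands (\ref{eq:formula}) up to its constant term.

\subsection{Proof of Theorem \ref{main}.}\label{unmarked}

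By Theorem \ref{formula}, $|M^\bullet_\tau(\Fq)|$ is a fixed rational function of $q$. We first extend this to curves without marking.

For $\sigma\in\Aut\Gamma$, let $n^\sigma_\tau(q)$ be the number of classes in $M^\bullet_\tau(\Fb)$ on which Frobenius acts as $\sigma$. By Burnside's lemma,
\[
|M_\tau(\Fq)|=\frac1{|\Aut\Gamma|}\sum_\sigma n^\sigma_\tau(q).
\]
The classes counted by $n^\sigma_\tau$ come from neighborhoods over $\Fb$ with a descent datum that permutes the pairs $(\cO(D_j),u_j)$ according to $\sigma$. The automorphism $\sigma$ fixes the fundamental cycle, hence $D_1$. As $\Gamma$ is a tree, the components in one orbit are disjoint. So an orbit of $d$ exceptional components descends to one projective line over $\mathbb{F}_{q^d}$. Definition \ref{nbhd} applies with orbits in the role of components.

The preceding arguments then apply to $\sigma$-invariant divisors, since the dimensions of coherent cohomology groups can be computed over $\Fb$. Four adjustments are needed.
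\begin{itemize}
\item The divisor $H$ is invariant, so in Lemma \ref{order} the components of an orbit can be added consecutively. Proposition \ref{key} is applied to one orbit at a time. The degrees in its two cases are taken on one geometric component.
\item If the value $\tau=\mu$ occurs, the class contains a quasi-homogeneous curve \cite{Sa1}. Then $\Gamma$ has a single vertex of valence $\ge3$. This vertex is fixed by $\sigma$, so the character $\lambda$ is still defined over $\Fq$.
\item In $\kappa$, an orbit of $d$ nodes of $D$ contributes $(q^d-1)^2$. An orbit of $d$ exceptional components contributes the number of configurations of $v_i$ points of $\mathbb{P}^1$ on which the Frobenius of $\mathbb{F}_{q^d}$ acts as $\sigma^d$, divided by $(q^{3d}-q^d)(q^d-1)$.
\item In $\cN_A$, the inclusion--exclusions run over $\sigma$-stable sets. A node of degree $d$ offers $q^d-1$ ratios, and it contributes the series $\Phi^\pm_{ij}(q^d,t^d)$.
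\end{itemize}
With these changes, (\ref{eq:formula}) computes $n^\sigma_\tau(q)$, which is again a rational function of $q$. So is $|M_\tau(\Fq)|$. A function in $\mathbb{Q}(q)$ that takes integer values at infinitely many integers is a polynomial. We call it $P_\tau$.

By Proposition \ref{dictionary}, a jet of $f$ of bounded order determines the class of $S$. So $M_\tau$ is the set of orbits of a connected algebraic group, the jets of contact equivalences, on a constructible set of jets. Both are defined over $\mathbb{Z}$. By Lang's theorem, the classes fixed by Frobenius are those with an equation over $\Fq$, as in the introduction.

By Rosenlicht's theorem \cite{Ro}, the complex space $M_\tau$ is a finite disjoint union of geometric quotients defined over $\mathbb{Q}$. Its Hodge--Deligne polynomial is the sum of theirs, and does not depend on the partition. After enlarging $p_0$, these varieties still parametrize the orbits in every characteristic greater than $p_0$. So their union has $P_\tau(q)$ points over $\Fq$. Katz's theorem \cite{Katz} states that a variety counted by a polynomial $P$ in this way has Hodge--Deligne polynomial $P(xy)$. In particular, $P_\tau$ has integer coefficients. \qed

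\begin{example}
Consider the curve $x(x+y^2)y(y+x^2)=0$ of \cite{G2}. Here $\mu=13$, the valences are $(2,3,3)$, $\kappa=1$ and $C=2D_1+3D_2+3D_3$. The minimum of $A\cdot(C-A)$ is $-1$. It is reached at
\[
D,\qquad D+D_2,\qquad D+D_3,\qquad D+D_2+D_3 .
\]
For these divisors, $\cN_A$ equals $(q-1)^2$, $q(q-1)$, $q(q-1)$ and $0$. The coefficient of $t^{-1}$ in (\ref{eq:formula}) is
\[
\frac{q^{-2}(q-1)^2+2q^{-3}q(q-1)}{1-q^{-2}}=1 .
\]
So the least Tjurina number is $12$, and a single class reaches it.
\end{example}

\begin{example}
Consider $m\ge3$ smooth curves with distinct tangents. Then $N=1$, $C=(m-2)D$ and $\Theta|_D=\cO\oplus\cO(2-m)$. Put $s=t/q$. Up to a scalar, a section is given by the line subbundle that it spans and by its divisor of zeros. Lemma \ref{local}(1) gives
\[
\sum_n\cN_{nD}z^n=(q-1)\Bigl(1+q^{m-1}z^{m-2}\frac{1-z}{1-q^2z}\Bigr)\prod_{j\ge1}\frac{1-s^jz}{1-q^2s^jz}.
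\]
Let $\Pi=(q-2)\cdots(q-m+2)$, which counts the moduli of the tangent cone. Then $\sum_{\tau<\mu}|M^\bullet_\tau(\Fq)|\,t^{\tau-\mu}$ is the polar part of
\[
\frac{\Pi}{J}\sum_{n=1}^{m-4}q^{-n}s^{-n(m-3-n)}\prod_{j=1}^n\frac{1-q^{-2}s^{j-1}}{1-s^j}.
\]
The first values are listed in Table \ref{tab}.
\begin{table}[ht]
\begin{tabular}{c|cccccc}
$\mu-\tau$ & $1$ & $2$ & $3$ & $4$ & $5$ & $6$\\ \hline
$m=5$ & $1$ & & & & & \\
$m=6$ & $1$ & $q+1$ & & & & \\
$m=7$ & $1$ & $q+1$ & $q^2+q$ & $q^2$ & & \\
$m=8$ & $1$ & $q+1$ & $q^2+q$ & $q^3+2q^2$ & $q^3-q$ & $q^4+q^3$
\end{tabular}
\medskip
\caption{\label{tab}The numbers $|M^\bullet_\tau(\Fq)|/\Pi$ for $m$ transverse smooth curves.}
\end{table}
\end{example}

\subsection{Proof of Theorem \ref{onepair}.}

For these classes, the argument of Proposition \ref{key} can be carried out in coordinates. Give $x$ and $y$ the degrees $a$ and $b$, and let $R_j$ be the part of degree $j$ of $R$. Put $f_0=y^a-x^b$. Its Milnor algebra has its socle in degree $ab+e$. Since $\Sigma$ is symmetric and $a+b\in\Sigma$, one has $e\notin\Sigma$. If $e<0$, then $M$ is a point, so we assume $e>0$.

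We use the classical description of $M$ \cite{LP,GHP}. Let $V$ be the affine space of the equations $f=f_0+f_1+\dots+f_e$, with $f_j\in R_{ab+j}$, taken modulo higher degrees. Then
\[
M=V/(\mathbf{U}\rtimes\mathbb{G}_m).
\]
Here $\mathbb{G}_m$ acts on $f_j$ with weight $j$, and $\mathbf{U}$ is the unipotent group of truncated contact equivalences of positive degree. Its Lie algebra is $\mathfrak{u}=\bigoplus_{j=1}^e\mathfrak{u}_j$, where $\mathfrak{u}_j$ consists of the pairs $(\xi_j,h_j)$ made of a vector field and a function of degree $j$. It acts by $\xi f-hf$. By spreading out, this description holds in large characteristic, with smooth stabilizers.

A Frobenius-stable orbit of $\mathbf{U}$ of dimension $d$ has $q^d$ rational points. So the number of such orbits is
\[
n_{\mathbf{U}}=\frac{\#\{(f,\xi,h)\in V\times\mathfrak{u}:\ \xi f=hf\}}{|\mathfrak{u}|}.
\]

Consider the map $\mathfrak{u}_j\to R_{ab+j}$ given by $\xi_jf_0-h_jf_0$. Its kernel consists of the pairs $(\varphi\,(ax\partial_x+by\partial_y),\,ab\,\varphi)$ with $\varphi\in R_j$. Its cokernel is dual to $R_{e-j}$, by the duality of the Milnor algebra. For $0\le j\le e$, the dimension of $R_j$ is $1$ if $j\in\Sigma$, and $0$ otherwise. Hence, for $\gamma\le e$,
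\[
\sum_{j=1}^\gamma(\dim R_{ab+j}-\dim\mathfrak{u}_j)=s_\gamma .
\]
The solutions with $(\xi,h)=0$ thus contribute $q^{s_e}=q$ to $n_{\mathbf{U}}$.

Suppose now that $(\xi,h)$ starts in degree $\gamma$. Its first term lies in the kernel above. So $\gamma\in\Sigma$, and there are $q-1$ choices for $\varphi$. In degree $ab+\gamma+j$, for $1\le j\le e-\gamma$, the equation reads
\[
j\varphi f_j+\xi_{\gamma+j}f_0-h_{\gamma+j}f_0=\text{terms chosen at earlier steps}.
\]
The left-hand side maps onto $R_{ab+\gamma+j}$. Indeed, $R/(f_0)$ is a domain in which $\varphi\ne0$, and its graded pieces have dimension $1$ in all degrees above $ab$. So these equations impose independent conditions. The solutions starting in degree $\gamma$ therefore contribute $(q-1)q^{s_\gamma}$, and
\[
n_{\mathbf{U}}=q+(q-1)\sum_{\gamma\in\Sigma,\ 0<\gamma<e}q^{s_\gamma}.
\]

The orbits of $\mathbf{U}$ are closed, and $\mathbb{G}_m$ contracts $V$ to $f_0$. So the orbit of $f_0$ is the only one fixed by $\mathbb{G}_m$. The others have finite stabilizers in $\mathbb{G}_m$. Each remaining point of $M(\Fq)$ thus accounts for $q-1$ Frobenius-stable orbits. Hence $|M(\Fq)|=1+(n_{\mathbf{U}}-1)/(q-1)$. Since $s_0=0$, this is the stated formula. \qed

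\begin{example}
Theorem \ref{onepair} gives the following values.
\begin{center}
\begin{tabular}{c|l}
$\Sigma$ & $|M(\Fq)|$\\ \hline
$\langle3,b\rangle$ & $\lfloor b/3\rfloor$\\
$\langle4,9\rangle$ & $2q+3$\\
$\langle5,6\rangle$ & $q+3$\\
$\langle6,7\rangle$ & $2q^2+2q+3$\\
$\langle7,8\rangle$ & $q^4+3q^3+3q^2+q+3$
\end{tabular}
\end{center}
The first three agree with the known normal forms \cite{Z,HH4}. For instance, the moduli space of $\langle5,6\rangle$ consists of a projective line and two points.
\end{example}

\begin{thebibliography}{99}

\bibitem{BGM} J. Brian\c{c}on, M. Granger, Ph. Maisonobe, \emph{Le nombre de modules du germe de courbe plane $x^a+y^b=0$}, Math. Ann. 279 (1988).

\bibitem{De} C. Delorme, \emph{Sur les modules des singularit\'es des courbes planes}, Bull. Soc. Math. France 106 (1978).

\bibitem{FR} P. Fortuny Ayuso, J. Rib\'on, \emph{Constructive solution of Zariski's moduli problem for plane branches}, arXiv:2405.13958.

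\bibitem{G1} Y. Genzmer, \emph{Dimension of the moduli space of a curve in the complex plane}, arXiv:1610.05998.

\bibitem{G2} Y. Genzmer, \emph{Number of moduli for an union of smooth curves in $(\mathbb{C}^2,0)$}, arXiv:2106.13623.

\bibitem{G3} Y. Genzmer, \emph{The Saito vector field of a germ of complex plane curve}, arXiv:2403.06587.

\bibitem{GH1} Y. Genzmer, M. E. Hernandes, \emph{On the Saito basis and the Tjurina number for plane branches}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{GH2} Y. Genzmer, M. E. Hernandes, \emph{On the Saito number of plane curves}, arXiv:2406.13729.

\bibitem{GHP} G.-M. Greuel, C. Hertling, G. Pfister, \emph{Moduli spaces of semiquasihomogeneous singularities with fixed principal part}, J. Algebraic Geom. 6 (1997).

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES 11 (1961).

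\bibitem{HH4} A. Hefez, M. E. Hernandes, \emph{Analytic classification of plane branches up to multiplicity 4}, J. Symbolic Comput. 44 (2009).

\bibitem{HH} A. Hefez, M. E. Hernandes, \emph{The analytic classification of plane branches}, Bull. London Math. Soc. 43 (2011).

\bibitem{HR} M. E. Hernandes, M. E. Rodrigues Hernandes, \emph{The analytic classification of plane curves}, Compositio Math. 160 (2024).

\bibitem{Kac} V. Kac, \emph{Root systems, representations of quivers and invariant theory}, in Lecture Notes in Math. 996, Springer, 1983.

\bibitem{Kato} K. Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Katz} N. Katz, appendix to T. Hausel, F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. 174 (2008).

\bibitem{LP} O. A. Laudal, G. Pfister, \emph{Local moduli and singularities}, Lecture Notes in Math. 1310, Springer, 1988.

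\bibitem{La1} H. Laufer, \emph{On rational singularities}, Amer. J. Math. 94 (1972).

\bibitem{La2} H. Laufer, \emph{Taut two-dimensional singularities}, Math. Ann. 205 (1973).

\bibitem{LN} A. Lins Neto, \emph{Construction of singular holomorphic vector fields and foliations in dimension two}, J. Differential Geom. 26 (1987).

\bibitem{LuP} I. Luengo, G. Pfister, \emph{Normal forms and moduli spaces of curve singularities with semigroup $\langle2p,2q,2pq+d\rangle$}, Compositio Math. 76 (1990).

\bibitem{Ma} J.-F. Mattei, \emph{Modules de feuilletages holomorphes singuliers I: \'equisingularit\'e}, Invent. Math. 103 (1991).

\bibitem{Pe} R. Peraire, \emph{Moduli of plane curve singularities with a single characteristic exponent}, Proc. Amer. Math. Soc. 126 (1998).

\bibitem{Ro} M. Rosenlicht, \emph{Some basic theorems on algebraic groups}, Amer. J. Math. 78 (1956).

\bibitem{Sa1} K. Saito, \emph{Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen}, Invent. Math. 14 (1971).

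\bibitem{Sa2} K. Saito, \emph{Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo 27 (1980).

\bibitem{Sch} O. Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016).

\bibitem{W} J. Wahl, \emph{Equisingular deformations of plane algebroid curves}, Trans. Amer. Math. Soc. 193 (1974).

\bibitem{Z} O. Zariski, \emph{The moduli problem for plane branches}, with an appendix by B. Teissier, University Lecture Series 39, Amer. Math. Soc., 2006.

\end{thebibliography}

\end{document}
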